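\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\tot}[1]{[\![#1]\!]}

\title{Local Codes, the Local Lemma,\\ and Fast Linear-Size Spectral Hypergraph Sparsification}
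\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\delta>0$, we give a randomized algorithm that turns an $n$-vertex weighted hypergraph of arbitrary rank $r$ into a spectral $\eps$-sparsifier with $O(n\eps^{-2}\log^2(2/\eps))$ hyperedges in time $\Ot(\sum_{e}|e|+n^{1+\delta})$. For fixed accuracy the size is linear in $n$, and the time is nearly linear on every input of size at least $n^{1+\delta}$. The nearly-linear time algorithm of Jambulapati, Liu and Sidford produces $O(n\eps^{-2}\log n\log r)$ hyperedges, and a recent rank-independent bound of Liu and Zhang is $O(n\eps^{-2}\log n)$.
\end{abstract}

\section{Introduction}

A sparsifier is a small reweighted part of a large object that can stand in for the whole. For graphs, independent sampling preserves the Laplacian quadratic form using $O(n\eps^{-2}\log n)$ edges \cite{SS11}. Correlated choices reduce this to $O(n\eps^{-2})$ \cite{BSS14}, and those choices can be made quickly \cite{LS15,LS17,JRT24}. This paper asks how quickly the corresponding logarithmic factors can be removed for hypergraphs.

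Let $\G=(V,E,w)$ be a hypergraph with $n$ vertices, $m$ hyperedges and positive weights. Its \emph{rank} is $r=\max_e|e|$. Following \cite{SY19}, the \emph{energy} of $x\in\R^V$ is
\[
f(x)=\sum_{e\in E}g_e(x)^2,\qquad g_e(x)=\sqrt{w_e}\,\max_{u,v\in e}|x_u-x_v|.
\]
A \emph{spectral $\eps$-sparsifier} is a reweighted subset of the hyperedges whose energy lies between $(1-\eps)f(x)$ and $(1+\eps)f(x)$ for every $x$. Jambulapati, Liu and Sidford \cite{JLS23} compute one with $O(n\eps^{-2}\log n\log r)$ hyperedges in time $\Ot(\sum_e|e|)$. Lee \cite{Lee23} proved the same size bound independently. Liu and Zhang \cite{LZ26} state the bound $O(n\eps^{-2}\log n)$ and leave linear size as an open question. All three use independent sampling, which needs the factor $\log n$ already for the complete graph. Our main result is the following.

\begin{theorem}[Hypergraph sparsification]\label{thm:main}
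There is an algorithm that, given a weighted hypergraph on $n$ vertices and $\eps,\delta\in(0,1)$, runs in time $\Ot(\sum_{e\in E}|e|+n^{1+\delta})$ and with high probability returns a spectral $\eps$-sparsifier with
\[
O\Big(\frac{n}{\delta\eps^{2}}\,\log\frac2\eps\,\log\frac{2}{\delta\eps}\Big)
\]
hyperedges.
\end{theorem}

For fixed $\delta$ and $\eps$ the sparsifier has $O(n)$ hyperedges, whatever the rank and the weights. Letting $\delta$ tend to zero slowly gives time $\Ot(\sum_e|e|)+n^{1+o(1)}$ and a size that exceeds $n$ by an arbitrarily slowly growing factor. Already for graphs $\Omega(n\eps^{-2})$ edges can be necessary \cite{ACK16}. The best conceivable statement would therefore be $O(n\eps^{-2})$ hyperedges in time $\Ot(\sum_e|e|)$. We do not prove that: our size has two extra factors of $\log(2/\eps)$, and our time has the extra term $n^{1+\delta}$.

The proof has two ingredients. The first is a compression scheme, which we call a \emph{local code}. It splits the vector $(g_e(x))_e$ into pieces, each of which has a short description starting from any point of its support. Such pieces are suited to the Lov\'asz Local Lemma, and only the few with very short descriptions must be listed. The second is a hierarchy of \emph{centers} in the hypergraph, which makes the descriptions independent of the rank.

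\paragraph{Paper Organization.} The rest of the introduction fixes notation, states a matrix version of the result, defines local codes and outlines the argument. Section~\ref{sec:linear} constructs codes for linear measurements. Section~\ref{sec:lll} turns codes into sparsifiers and proves the matrix version, whose size depends on the rank. Section~\ref{sec:rank} removes the rank and proves Theorem~\ref{thm:main}.

\subsection{General Notation}

The letter $C$ denotes a large constant that may change between occurrences, and $a\lesssim b$ means $a\le Cb$. Logarithms are to base $2$. High probability means probability $1-n^{-C}$, and our constants may depend on this exponent. We count arithmetic operations on reals, and $\Ot$ hides polylogarithmic factors in the input size and in the ratio of the extreme weights. We put
\[
d=\lfloor m/n\rfloor,\qquad \kappa=c_0\,\delta\log n,
\]
where the constant $c_0>0$ is so small that every factor $2^{O(\kappa)}$ below is $O(n^\delta)$.

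A \emph{scale} is a number $h\in2^{\mathbb Z}$. For nonnegative numbers $t_h$ indexed by the scales, write $\tot{t}=\sum_hh^2t_h$. Summing a geometric series gives, for any vector $y$ and any $\gamma>0$,
\begin{equation}\label{eq:level}
\tot{\#\{j:|y_j|\ge\gamma h\}}\le 2\gamma^{-2}\|y\|_2^2 .
\end{equation}

We use the following standard tools. Symmetric diagonally dominant systems can be solved in nearly-linear time by a linear operator of inverse polynomial error \cite{ST14}. Such errors are far below the tolerances we need, so we treat the solves as exact. A Laplacian can be approximated within a factor $2$ by one with $\Ot(n)$ edges in nearly-linear time \cite{SS11}. Finally, there is a random linear sketch with $\Ot(\gamma^{-2})$ rows from which one recovers, in time $\Ot(\gamma^{-2})$ and with high probability, a sparse approximation of a vector $y$ with entrywise error at most $\gamma\|y\|_2$ \cite{CCF04,LNNT16}.

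\subsection{Matrix Hypergraphs}

In the \emph{matrix hypergraphs} of \cite{JLS23}, the rows $a_j\in\R^n$ of a matrix $\mathbf A$ are partitioned into $m$ groups of size at most $r$, with $r\ge2$. A group $e$ plays the role of a hyperedge, with $g_e(x)=\max_{j\in e}|\langle a_j,x\rangle|$. The size bound in \cite{JLS23} for this setting is $O(n\eps^{-2}\log r)$ times the logarithm of the number of rows. We remove that logarithm.

\begin{theorem}[Matrix hypergraph sparsification]\label{thm:matrix}
For $\eps,\delta\in(0,1)$, a spectral $\eps$-sparsifier of a matrix hypergraph with $O\big(\frac{n}{\delta\eps^2}\log\frac2\eps\log\frac{r}{\delta\eps}\big)$ groups can be computed with high probability in time $\Ot(\nnz(\mathbf A)+n^\omega+n^{2+\delta})$.
\end{theorem}

\subsection{Local Codes}

\begin{definition}[Local code]
A \emph{code} on a set $\Omega$ of \emph{sites} is a deterministic decoder. It is started at a site, called the root. It reads at least one bit from a stream, and when it halts it either fails or outputs a nonzero function $p:\Omega\to\R$ of finite support. The \emph{cost} $c(p)$ is the least $t$ such that, from \emph{every} root in $\supp p$, some run outputs $p$ after reading at most $t$ bits. A function of finite cost is a \emph{piece}. The code is \emph{fast} if every run can be simulated, until it halts or asks for more than $\kappa$ bits, in time $\Ot(2^{O(\kappa)})$.
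\end{definition}

The strings on which the decoder halts from a given root are prefix-free. Kraft's inequality therefore gives
\begin{equation}\label{eq:kraft}
\sum_{p:\ \alpha\in\supp p}2^{-c(p)}\le1\qquad\text{for every site }\alpha .
\end{equation}
A \emph{representation} of $u:\Omega\to\R$ is a finite multiset $\cP$ of pieces with sum $u$. Its cost $c$ is the sum of their costs. For $I\subseteq\Omega$, let $N(I)$ be the number of pieces whose support meets $I$, and let $Z(I)=\sum_{p\in\cP}|I\cap\supp p|$. We omit $I$ when it is all of $\Omega$.

Codes on disjoint sets of sites combine into one code. A code can also be restricted to a subset of its sites by restricting the outputs, and this increases none of $c$, $N$, $Z$. The third operation computes new values from old ones.

\begin{definition}[Gate]
A \emph{gate} with integer parameter $R\ge2$ consists of a set $O$ of new sites and, for each $o\in O$, a set $\partial o\subseteq\Omega$ of inputs and a function $\phi_o:\R^{\partial o}\to\R$ with $\phi_o(0)=0$. Each $\partial o$ has at most $R$ sites, and each site lies in at most $R$ of these sets. The gate extends $u$ to $O$ by $u(o)=\phi_o(u|_{\partial o})$.
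\end{definition}

In all our gates the input relation is explicit and $\phi_o$ can be evaluated in time $R^{O(1)}$.

\begin{lemma}\label{lem:gate}
Given a code on $\Omega$ and a gate with input set $I=\bigcup_o\partial o$, there is a code on $\Omega\cup O$ with the following properties.
\begin{enumerate}
\item[(i)] Every representation of $u$ yields a representation of the extension of $u$ whose pieces have disjoint supports on $O$. The cost grows by at most $C\big(N(I)\log R+Z(I)/R\big)$.
\item[(ii)] On subsets of $\Omega$, neither $N$ nor $Z$ grows. If each $\phi_o$ vanishes whenever its inputs in a set $I'\subseteq I$ vanish, then the new $N(O)$ is at most the old $N(I')$.
\item[(iii)] If a run reads $t$ bits and its output is not zero on $O$, then $t\ge\log R$, and the output has at most $R^4t$ nonzero values on $O$.
\end{enumerate}
A code built from fast codes by unions, restrictions and $\Ot(1)$ gates is fast.
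\end{lemma}

\begin{proof}
Call two pieces of the representation adjacent if both meet the same set $\partial o$. Replace each connected component by the sum of its pieces, extended through the gate, and discard zero functions. Each $\partial o$ is met by at most one component. So the new functions have disjoint supports on $O$ and add up to the extension of $u$, and (ii) holds.

The new decoder works as follows. If the root is some $o\in O$, it reads $\lceil\log R\rceil$ bits naming a site of $\partial o$, and moves the root there. It then runs the old decoder. If the resulting function misses $I$, that function is the output. Otherwise the decoder reads $\lceil\log R\rceil$ padding bits and performs a breadth-first search.

To process a decoded function $p$ in this search, list all sites of all sets $\partial o$ that meet $\supp p$. There are at most $R^2|I\cap\supp p|$ of them. Cut the list into blocks of length $R^3$, the last possibly shorter. For each block, read a sequence of records ended by a $0$ bit. A record is a $1$ bit, a position in the block, and a run of the old decoder rooted at that position. When all decoded functions are processed, output their sum extended through the gate.

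Every piece can be decoded from every site of its support. Hence every component can be decoded from every site of its own support, using one record for each piece after the first. A piece that misses $I$ needs no additional bits. A piece $p$ that meets $I$ accounts for $O(\log R)+|I\cap\supp p|/R$ additional bits. This proves (i). Each block uses at least one bit, so a run of $t$ bits lists at most $R^3t$ sites, which gives (iii).

Finally, a run of at most $\kappa$ bits makes at most $\kappa$ calls to the original decoders and performs at most $\kappa$ searches, each in a gate with $R\le2^\kappa$. By (iii), all functions that it handles have support of size $\Ot(2^{O(\kappa)})$. This gives the last claim.
\end{proof}

\subsection{Overview of the Argument}

We repeatedly choose signs $s_e=\pm1$ for most hyperedges and multiply their weights by $1+s_e$. The task is to make $\sum_es_eg_e(x)^2$ small compared with $f(x)$ for all $x$. A chaining argument would approximate $g(x)/h$ at each scale $h$ and take a union bound over the approximations. It pays $\log n$ bits to name each hyperedge that it uses. A local code pays only $O(\log d)$ bits for each, because every name is given relative to what has already been decoded. The one name of length $\log m$ is that of the root, and the Local Lemma does not charge for it.

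There are too many pieces to check them all. We list those of cost at most $\kappa$, of which there are $O(n^{1+\delta})$, and resample until they all have small discrepancy. A piece of larger cost can absorb the $\log m$ bits for its root at the price of a factor $O(1/\delta)$. It is therefore handled by a union bound, without ever being examined.

For matrix hypergraphs each name costs $O(\log(dr))$ bits. To remove $r$ for ordinary hypergraphs, we compare a vertex of degree about $d\cdot64^\ell$ with an average of centers of its hyperedges. Centers are few, so their effective resistances can be made small and their values are cheap to describe. A vertex differs from its average only when its hyperedges carry much energy. This condition is itself cheap to describe, and it tells the decoder where to look.

\subsection{Related Work}

\paragraph{Hypergraph sparsification.} Spectral hypergraph sparsifiers were introduced in \cite{SY19} and improved in \cite{BST19,KKTY21b,KKTY21} before the results quoted above. For cuts, $O(n\eps^{-2}\log n)$ hyperedges suffice by \cite{CKN20}. The work closest to ours is \cite{JLS23}. We use its group leverage score overestimates in Theorem~\ref{thm:matrix}. Lemma~\ref{lem:centers} extends the idea, from \cite{KKTY21,JLS23}, of spreading the weight of a hyperedge over pairs so as to balance resistances. We do not use the result of \cite{LZ26}.

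\paragraph{Linear-size sparsifiers.} Theorem~\ref{thm:main} trades size against time in the same way as the graph algorithm of Lee and Sun \cite{LS15}, although the methods differ. Volume arguments have recently given linear-size sparsifiers for $\ell_1$ norms \cite{RR26}, without a polynomial-time construction, and optimal sparsifiers for abelian Cayley graphs \cite{BKMT26}.

\paragraph{Borrowed techniques.} Halving a graph by applying the Local Lemma to connected sets goes back to Frieze and Molloy \cite{FM99} and Bilu and Linial \cite{BL06}. Bansal, Svensson and Trevisan \cite{BST19} used it to obtain sparsifiers with additive error. Resampling only a small core of the bad events is due to Haeupler, Saha and Srinivasan \cite{HSS11}. Section~\ref{sec:linear} uses the perceptron bound \cite{Nov62}, Maurey's sampling argument \cite{Pis81}, and a variant of the maximum adjacency ordering \cite{NI92}.

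\paragraph{Future work.} One factor of $\log(2/\eps)$ in Theorem~\ref{thm:main} is the length of a name, and the other is the number of scales to which a hyperedge contributes. Removing them with a comparably fast algorithm remains open here, as does removing the term $n^{1+\delta}$.

\section{Local Codes for Linear Measurements}\label{sec:linear}

In this section we encode $Ax$ for a linear map $A$ with short rows. The cost depends only logarithmically on the operator norm of $A$, and not at all on the number of rows.

\begin{theorem}[Coding linear measurements]\label{thm:linear}
Let $A$ be a linear map from a Euclidean space to $\R^J$, with rows $a_j$. Let $\rho,\theta$ be powers of two and let $D\ge2$. Suppose that $\|a_j\|\le\rho$ for all $j$ and $\|Ax\|_2^2\le D\rho^2\|x\|^2$ for all $x$. Then there is a code on $J$ with the following property. For every $x$ there are vectors $u_h$ with $\|u_h-Ax/h\|_\infty\le\theta$, and representations of them such that
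\[
\tot{N}\lesssim(\rho/\theta)^2\|x\|^2,\qquad
\tot{c}\lesssim(\rho/\theta)^2\|x\|^2\log D,\qquad
\tot{Z}\lesssim(\rho/\theta)^2\|x\|^2D .
\]
The code is fast. If $D>2^\kappa$, no preprocessing is needed. Otherwise a randomized preprocessing, which succeeds with high probability, uses $\Ot(2^{O(\kappa)})$ multiplications by $AA^\top$ and $\Ot(|J|2^{O(\kappa)})$ further time.
\end{theorem}

We may assume $\rho=1$ and $\theta=4$. Indeed, the general case follows by applying this one to $A/\rho$ at the scale $h\theta/(4\rho)$ and multiplying all outputs by $\theta/4$. Put $K(j,i)=\langle a_j,a_i\rangle$. Then $|K(j,i)|\le1$, and every row and column of $K$ has squared norm at most $D$.

When $D\le2^\kappa$, the preprocessing computes a matrix $\widetilde K$ such that, entrywise,
\begin{equation}\label{eq:Kt}
|\widetilde K-K|\le\zeta:=2^{-C\kappa},\qquad |\widetilde K|\le|K| .
\end{equation}
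To do so, apply one sketch with $\Ot(D/\zeta^2)$ rows to all rows of $K$ at once, and recover each row with entrywise error $\zeta/3$. Then shrink all entries towards zero by $2\zeta/3$. A nonzero entry of $\widetilde K$ has $|K|\ge\zeta/3$, so each row and column of $\widetilde K$ has at most $9D/\zeta^2$ nonzero entries.

We first write $Ax/h$ approximately as a short sum of columns of $K$. A \emph{token} is an index $i\in J$ with a sign $\sigma_i$. In a multiset of tokens, copies of the same index count as different tokens.

\begin{lemma}\label{lem:perceptron}
For every $x$ and $h$ there is a multiset $S$ of $k_h$ tokens such that $y_h=\sum_{i\in S}\sigma_iK(\cdot,i)$ satisfies $\|y_h-Ax/h\|_\infty\le1$. Moreover $\tot{k}\le2\|x\|^2$, and for every power of two $\gamma\le1$,
\begin{equation}\label{eq:ysupp}
\tot{\#\{j:|y_h(j)|\ge\gamma\}}\lesssim D\gamma^{-3}\|x\|^2 .
\end{equation}
\end{lemma}

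\begin{proof}
Start with $\hat x=0$ and go through the scales in decreasing order. At scale $h$, as long as some $j$ has $|\langle a_j,x-\hat x\rangle|>h$, add $\pm ha_j$ to $\hat x$, using the sign of this inner product. Each step lowers $\|x-\hat x\|^2$ by at least $h^2$. So the numbers $n_h$ of steps satisfy $\tot{n}\le\|x\|^2$.

Let $\hat x_h$ be the vector after scale $h$, and let $y_h=A\hat x_h/h$. A step at scale $h'\ge h$ counts as $h'/h$ tokens. Thus $k_h=\sum_{h'\ge h}n_{h'}h'/h$, and $\tot{k}\le2\|x\|^2$.

Now let $h'=\gamma h/4$. The vector $\hat x_h-\hat x_{h'}$ is a combination of rows with total coefficient at most $hk_h+h'k_{h'}$, and its inner product with each row is at most $2h$ in absolute value. Hence
\[
\|\hat x_h-\hat x_{h'}\|^2\le2h(hk_h+h'k_{h'}).
\]
The sum of these bounds over $h$ is $O(\|x\|^2/\gamma)$. If $|y_h(j)|\ge\gamma$, then $|\langle a_j,x\rangle|\ge\gamma h/4$ or $|\langle a_j,\hat x_h-\hat x_{h'}\rangle|\ge\gamma h/2$. The first case is counted by \eqref{eq:level}. The second occurs for at most $4D\|\hat x_h-\hat x_{h'}\|^2/(\gamma h)^2$ indices. This gives \eqref{eq:ysupp}.
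\end{proof}

Many weakly correlated tokens can add up to a large value at one site, so $y_h$ does not split directly into local parts. It does split when the signs are random.

\begin{lemma}\label{lem:random}
For every integer $\ell\ge0$ there is a fast code on $J$ with the following property. Let $S$ be a multiset of tokens with independent uniform signs, and let $q=2^\ell\sum_{i\in S}\sigma_iK(\cdot,i)$. Then there is a representation of a vector $v$ with $\|v-q\|_\infty\le4^{-\ell}/8$ such that
\[
\E N\le7|S|,\qquad \E c\lesssim(\ell+\log D)|S|,\qquad \E Z\le C^{\ell+1}D|S| .
\]
\end{lemma}

\begin{proof}
Put $\beta=4^{-\ell}/32$ and $\eta=\beta^4/16^\ell$. Join each pair of tokens by an edge of weight
\[
W(i,i')=\sum_jK(j,i)^2K(j,i')^2 .
\]
Starting from $S$, repeatedly split a part along a cut of weight less than $\eta$. We obtain a partition into \emph{clusters} that does not depend on the signs. The total weight between clusters is at most $\eta|S|$, and every cut of a cluster has weight at least $\eta$.

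Call a cluster $P$ of $t$ tokens \emph{small} if $t(\ell+\log D)\le\kappa$. Let $K_P=\widetilde K$ if $P$ is small and $K_P=K$ otherwise. Define $W_P$ from $K_P$ as $W$ was defined from $K$, and put
\[
q_P=2^\ell\sum_{i\in P}\sigma_iK(\cdot,i),\qquad
\tilde q_P=2^\ell\sum_{i\in P}\sigma_iK_P(\cdot,i),\qquad
p_P=\tilde q_P\cdot\one[|\tilde q_P|>2\beta].
\]
For a small cluster, \eqref{eq:Kt} gives $|W_P-W|\le4\zeta D$ and $|\tilde q_P-q_P|\le2^\ell t\zeta$. Also $t$, $2^\ell$ and $D$ are at most $2^\kappa$. So if the constant in $\zeta$ is large, then for every cluster $|\tilde q_P-q_P|\le\beta$, and every cut of $P$ has $W_P$-weight at least $\eta'=\eta/2$.

\emph{Decoding a cluster.} We show that $p_P$ has cost $O(t(\ell+\log D))$. The string gives $t$ in unary, followed by $\lceil t(\ell+\log D)\rceil$ padding bits. Thus a run of at most $\kappa$ bits uses only the sparse matrix $\widetilde K$, and the decoder below is fast.

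If the root $j$ lies in $\supp p_P$, then some token $i$ of $P$ has $|K_P(j,i)|\ge\beta2^{-\ell}/t$. At most $D4^\ell t^2/\beta^2$ indices satisfy this inequality, so this first token is named with $O(\ell+\log(Dt))$ bits.

The other tokens are revealed one at a time. The \emph{field} at an index $i$ is the sum of $W_P(i,i')$ over the revealed tokens $i'$. For each $a\ge0$ the decoder keeps a queue of the indices with field at least $\eta'2^{-a}$, in the order in which they reached this value, with ties broken in a fixed way. Each token adds at most $D^2$ to the total field, so queue $a$ has length at most $tD^22^a/\eta'$.

At each step the encoder takes the least $a$ for which queue $a$ contains the index of an unrevealed token of $P$. It reveals the first such token in that queue. The unrevealed tokens have total field at least $\eta'$, so $a\le\lceil\log t\rceil$. Within each queue, the positions used never decrease.

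For $a\ge1$, let $t_a$ be the number of steps that use a queue numbered $a$ or higher. Cut the order of revelation just before each of these steps, forming $t_a+1$ blocks. At such a step every unrevealed token has field less than $\eta'2^{1-a}$. So the total weight between blocks is at most $t\eta'2^{1-a}$. It is also at least $t_a\eta'/2$, by the lower bound on cuts. Hence $t_a\le4t2^{-a}$, and the queue numbers used in all steps sum to at most $4t$.

A step is described by the sign of the token, by $a$ in unary, and by the advance in position since queue $a$ was last used. Divide this advance by $\lceil4^aD^2/\eta'\rceil$, and write the quotient in unary and the remainder in binary. The quotients for queue $a$ sum to at most $t2^{-a}$. The total length is therefore $O(t\log(D/\eta'))=O(t(\ell+\log D))$.

\emph{Correcting the error.} For a site $j$, let $V_P(j)=\sum_{i\in P}K(j,i)^2$. Call a cluster with the largest $V_P(j)$ the owner of $j$, and let $V'(j)$ be the sum of $V_P(j)$ over the other clusters. For each non-owner $P$ we have $V'(j)\le\sum_{P'\ne P}V_{P'}(j)$. Consequently
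\[
\sum_jV'(j)^2\le\sum_{P\ne P'}\sum_jV_P(j)V_{P'}(j)\le2\eta|S| .
\]
The variables $(q_P-p_P)(j)$ are symmetric, and independent for different clusters. Each has absolute value at most $\min\{3\beta,|q_P(j)|\}$, and $\E q_P(j)^4\le3\cdot16^\ell V_P(j)^2$. Let $\xi_j$ be their sum over the non-owners. Then $\E\xi_j^4\le3\cdot16^\ell V'(j)^2$, and so
\begin{equation}\label{eq:fourth}
\E\sum_j(\xi_j/\beta)^4\le6|S| .
\end{equation}
At each site with $|\xi_j|>\beta$, add a piece supported on $j$ alone, whose value is the multiple of $\beta$ nearest to $\xi_j$. One initial bit distinguishes these pieces from clusters. We pad their strings to length at least $\ell+\log D$, so each costs $O(\ell+\log D+\log|\xi_j/\beta|)$.

The sum $v$ of these pieces and the nonzero $p_P$ has error at most $4\beta$. The bounds on $N$ and $c$ follow from \eqref{eq:fourth}. For $Z$, note that $|\supp p_P|\le\|q_P\|_2^2/\beta^2$ and $\E\|q_P\|_2^2\le4^\ell D|P|$.
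\end{proof}

Repeated random halving now reduces fixed signs to random signs.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Fix $h$, and let $S_0$ be the multiset from Lemma~\ref{lem:perceptron}. Obtain $S_{\ell+1}$ from $S_\ell$ by keeping each token independently with probability $1/2$. Put
\[
y^\ell=2^\ell\sum_{i\in S_\ell}\sigma_iK(\cdot,i).
\]
Then $\E|S_\ell|=2^{-\ell}k_h$ and $\E\|y^\ell-y^0\|_2^2\le2^\ell Dk_h$, and almost surely $S_\ell$ is eventually empty. Given $S_\ell$, the difference $y^\ell-y^{\ell+1}$ is a sum with independent uniform signs, as in Lemma~\ref{lem:random}. Let $v^\ell$ be the approximation of it given by that lemma.

Put $u^\ell=0$ when $S_\ell$ is empty. Going down in $\ell$, define by a gate on a fresh copy of $J$
\[
u^\ell=(u^{\ell+1}+v^\ell)\cdot\one\big[|u^{\ell+1}+v^\ell|>4^{-\ell}\big],
\]
and restrict the code to the new sites. Each decoder in this chain reads a bit before calling the next one. So the recursion defines one code, independent of $x$ and of the random choices. A run of $\kappa$ bits reaches depth at most $\kappa$, so this code is fast.

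By downward induction,
\[
\|u^{\ell+1}+v^\ell-y^\ell\|_\infty\le\tfrac12\,4^{-\ell},\qquad \|u^\ell-y^\ell\|_\infty\le\tfrac32\,4^{-\ell}.
\]
In particular $\|u^0-Ax/h\|_\infty\le4$, and $u^\ell(j)\ne0$ implies $|y^\ell(j)|\ge\frac124^{-\ell}$. Therefore
\[
|\supp u^\ell|\le\#\{j:|y^0(j)|\ge4^{-\ell-1}\}+16^{\ell+1}\|y^\ell-y^0\|_2^2 .
\]
With \eqref{eq:ysupp}, this gives $\tot{\E|\supp u^\ell|}\le C^{\ell+1}D\|x\|^2$.

The pieces entering gate $\ell$ arise by merging pieces of the vectors $v^{\ell'}$ with $\ell'\ge\ell$. So its inputs satisfy $\tot{\E N}\lesssim2^{-\ell}\|x\|^2$ and $\tot{\E Z}\le C^{\ell+1}D\|x\|^2$. Give this gate the parameter $R=\lceil(2^\ell D)^{C'}\rceil$ for a large constant $C'$. By Lemmas~\ref{lem:gate} and~\ref{lem:random}, the representation of $u^0$ has
\[
\tot{\E c}\lesssim\sum_{\ell\ge0}2^{-\ell}(\ell+\log D)\|x\|^2\lesssim\|x\|^2\log D .
\]
It also has $\tot{\E N}\lesssim\|x\|^2$ and $\tot{\E Z}\lesssim D\|x\|^2$. For each $h$, fix an outcome in which $c/\log D+N+Z/D$ is at most its expectation.
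\end{proof}

\section{Size Bound from the Local Lemma}\label{sec:lll}

This section applies to both ordinary and matrix hypergraphs. It shows that a code for the values $g_e(x)$ gives a sparsification algorithm.

\begin{definition}[Energy code]\label{def:energy}
An \emph{energy code of rate $\Lambda$} for $E'\subseteq E$ is a fast code on $E'$ with the following property. For every $x$ there are nonnegative vectors $u_h\in\R^{E'}$ such that
\[
g_e(x)/h-20\le u_h(e)\le g_e(x)/h,\qquad u_h(e)=0\ \text{ if }g_e(x)\le h,
\]
and each $u_h$ has a representation by pieces with disjoint supports, where $\tot{N}\lesssim f(x)/d$ and $\tot{c}\lesssim\Lambda f(x)/d$.
\end{definition}

By disjointness and \eqref{eq:level}, these representations also have $\tot{Z}\lesssim f(x)$. We need the following form of the constructive Local Lemma.

\begin{theorem}[\cite{MT10,HSS11}]\label{thm:lll}
Consider a finite family of events determined by independent variables, and write $B\sim B'$ when two events share a variable. Suppose that numbers $\chi_B\in(0,1)$ satisfy $\Pr[B]\le\chi_B\prod_{B'\sim B}(1-\chi_{B'})$ for all $B$ in the family. Repeatedly resample the variables of an event of the family that holds. This process ends after at most $\sum_B\chi_B/(1-\chi_B)$ resamplings in expectation. Any other event $F$ holds at the end with probability at most $\Pr[F]\prod_{B\sim F}(1-\chi_B)^{-1}$.
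\end{theorem}

\begin{lemma}[Finding signs]\label{lem:signs}
Suppose we have an energy code of rate $\Lambda\ge\log d$ for $E'$, where $d\ge2$ and $M:=\delta d/\Lambda\ge2$. In time $\Ot(m+n^{1+\delta})$ we can find $s\in\{\pm1\}^{E'}$ such that, with probability $1-m^{-C}$,
\[
\Big|\sum_{e\in E'}s_eg_e(x)^2\Big|\lesssim\sqrt{\frac{\log M}{M}}\;f(x)\qquad\text{for all }x .
\]
\end{lemma}

\begin{proof}
Take two copies of the code, to represent $u_h$ and $u_{2h}$. Apply a gate with parameter $d$ that computes
\[
\Delta_h(e)=\big(u_h(e)^2-4u_{2h}(e)^2\big)\cdot\one[u_h(e)\le M],
\]
and restrict to its output. By Lemma~\ref{lem:gate}, each $\Delta_h$ is a sum of pieces with disjoint supports and total cost $c_h$, where $\tot{c}\lesssim\Lambda f(x)/d$. Every piece $p$ of this code has
\begin{equation}\label{eq:piece}
c(p)\ge\log d,\qquad|\supp p|\le d^4c(p).
\end{equation}

Let $s$ be uniformly random, let $\lambda^2=C/\delta$, and let $B_p$ be the event
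\[
|\langle s,p\rangle|>\lambda\sqrt{c(p)}\,\|p\|_2 .
\]
Hoeffding's inequality gives $\Pr[B_p]\le2e^{-\lambda^2c(p)/2}$. Put $\chi_p=2^{-5c(p)}$. By \eqref{eq:kraft} and \eqref{eq:piece}, the numbers $\chi_p$ of the pieces containing a given hyperedge sum to at most $d^{-4}$. Hence for every piece $p$,
\[
\prod_{p':\ \supp p'\cap\supp p\ne\emptyset}(1-\chi_{p'})\ge\exp\big(-2d^{-4}|\supp p|\big)\ge e^{-2c(p)} .
\]
Theorem~\ref{thm:lll} therefore applies to the events $B_p$ with $c(p)\le\kappa$.

If $d>2^\kappa$, there are no such events. Otherwise $m\le2^{\kappa+1}n$, and we find these pieces and their costs by decoding all strings of length at most $\kappa$ from all roots. Each hyperedge lies in at most $2^\kappa$ listed pieces, and each of them has support at most $d^4\kappa$. So a resampling takes time $\Ot(2^{O(\kappa)})$, and the expected number of resamplings is at most $m$. We restart after $2m$ resamplings, at most $O(\log m)$ times. Conditioning on a successful attempt at most doubles the probability of any event.

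An unlisted piece has $c(p)\ge\frac12(\kappa+\log d)=\Omega(\delta\log m)$. Also $\sum_p2^{-c(p)}\le m$ by \eqref{eq:kraft}. By Theorem~\ref{thm:lll}, the probability that some unlisted $B_p$ holds is at most
\[
\sum_{p:\ c(p)>\kappa}4e^{-(\lambda^2/2-2)c(p)}\le m^{-C},
\]
provided the constant in $\lambda$ is large enough.

Suppose that no $B_p$ holds, and fix $x$. Disjointness and Cauchy--Schwarz give
\[
|\langle s,\Delta_h\rangle|\le\lambda\sqrt{c_h}\,\|\Delta_h\|_2 .
\]
Write $g_e=g_e(x)$. Definition~\ref{def:energy} implies
\[
g_e^2=\sum_hh^2\big(u_h(e)^2-4u_{2h}(e)^2\big),\qquad\big|u_h(e)^2-4u_{2h}(e)^2\big|\le80g_e/h .
\]
The terms omitted from $\Delta_h$ have $h<g_e/M$, so they contribute $O(g_e^2/M)$ in absolute value. A term that remains is nonzero only if $h<g_e\le(M+20)h$, which holds for $O(\log M)$ scales. Thus $\sum_hh^2\|\Delta_h\|_2^2\lesssim f(x)\log M$. A second use of Cauchy--Schwarz gives
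\[
\Big|\sum_{e\in E'}s_eg_e^2\Big|\lesssim\lambda\sqrt{\frac{\Lambda f(x)}d}\,\sqrt{f(x)\log M}+\frac{f(x)}M\lesssim\sqrt{\frac{\log M}M}\,f(x).\qedhere
\]
\end{proof}

\begin{lemma}[Iterated halving]\label{lem:iterate}
Fix $r_0\ge1$. Suppose that for each reweighted subhypergraph with $d$ above a constant we can construct an energy code of rate $\log(dr_0)$ for at least half of its hyperedges. Then $O(\log m)$ such constructions and $\Ot(m+n^{1+\delta})$ further time give, with high probability, a spectral $\eps$-sparsifier of size $O\big(\frac{n}{\delta\eps^2}\log\frac2\eps\log\frac{2r_0}{\delta\eps}\big)$.
\end{lemma}

\begin{proof}
Let $M^*=C\eps^{-2}\log(2/\eps)$. While $d>M^*$ and $M=\delta d/\log(dr_0)>M^*$, find signs by Lemma~\ref{lem:signs}. Negate them if necessary, so that at least half are $-1$. Multiply the weight of each $e\in E'$ by $1+s_e$.

Each round removes at least a quarter of the hyperedges, so $M$ falls geometrically. The relative errors therefore sum to $O(\sqrt{\log M^*/M^*})\le\eps/3$, and they compound to at most $\eps$. At the end $d\le\delta^{-1}M^*\log(2dr_0)$ or $d\le M^*$, and either inequality gives the stated size. The ratio of the extreme weights grows by at most a factor $m^{O(1)}$.
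\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
We use the group leverage score overestimates of \cite[Sections 1.3 and 2]{JLS23}. In time $\Ot(\nnz(\mathbf A)+n^\omega)$ they provide a nonnegative diagonal matrix $\mathbf W$, whose entries sum to $1$ on each group, and numbers $\tau_e\ge0$ such that
\[
\sum_e\tau_e=O(n),\qquad g_e(x)^2\le\tau_e\,x^\top\mathbf A^\top\mathbf W\mathbf Ax\quad\text{for all }e,x .
\]
The set $E'=\{e:\tau_e\le C/d\}$ contains at least half of the groups. In the same time, compute a matrix $\mathbf Q$ that approximates $\mathbf A^\top(\mathbf W+\mathbf I/r)\mathbf A$ within a factor $2$, and its pseudoinverse \cite{CLM15}. Work modulo the kernel of $\mathbf Q$, with $\|x\|^2=x^\top\mathbf Qx/d\lesssim f(x)/d$.

The rows of the groups in $E'$ satisfy Theorem~\ref{thm:linear} with $\rho=O(1)$ and $D=O(dr)$. Apply it with $\theta=1$, and let $\hat y$ be the resulting approximation of $\mathbf Ax/h$. A gate with parameter $O(dr)$ computes $u_h(e)=\max_{j\in e}(|\hat y_j|-2)_+$. By Lemma~\ref{lem:gate}, this is an energy code of rate $\log(dr)$.

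Preprocessing is needed only if $D\le2^\kappa$. In that case there are $O(n2^\kappa)$ rows, and it takes time $\Ot(n^22^{O(\kappa)})$. Now apply Lemma~\ref{lem:iterate} with $r_0=r$.
\end{proof}

\section{Removing the Dependence on the Rank}\label{sec:rank}

We return to ordinary hypergraphs. Theorem~\ref{thm:main} follows from Lemma~\ref{lem:iterate}, with $r_0=1$, and the next theorem.

\begin{theorem}\label{thm:code}
If $d\ge2$, then in time $\Ot(\sum_e|e|+n^{1+\delta})$ we can construct, with high probability, an energy code of rate $\log d$ for at least half of the hyperedges.
\end{theorem}

\subsection{Centers and Their Resistances}

For $\ell\ge1$, build a set $U_\ell'$ greedily. As long as some vertex lies in at least $d64^\ell$ hyperedges that miss $U'_\ell$, add it to $U_\ell'$. Then $|U'_\ell|\le m/(d64^\ell)\le2n/64^\ell$. Put $U_0=V$ and $U_\ell=\bigcup_{i\ge\ell}U_i'$. These sets are nested, $|U_\ell|\le3n/64^\ell$, and only $O(\log n)$ of them are nonempty.

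The \emph{level} $\lev(e)$ is the largest $\ell$ such that $e$ meets $U_\ell$. Choose a \emph{center} $z(e)\in e\cap U_{\lev(e)}$. By construction,
\begin{equation}\label{eq:unhit}
\text{each vertex lies in fewer than }d64^{\ell+1}\text{ hyperedges of level at most }\ell .
\end{equation}
Let $b_e$ be the power of two with $b_e\le\sqrt{w_e}<2b_e$. For $v\in e$, define
\[
y_{e,v}(x)=b_e(x_v-x_{z(e)}),\qquad\text{so that}\quad|y_{e,v}(x)|\le g_e(x).
\]

\begin{lemma}\label{lem:centers}
In time $\Ot(\sum_e|e|)$ we can find, with high probability, a set $E_1$ of at least $0.9m$ hyperedges and a Laplacian quadratic form $Q_1\le2f$ such that the following hold for all $x$.
\begin{enumerate}
\item[(a)] If $v\in e\in E_1$, then $y_{e,v}(x)^2\lesssim Q_1(x)/d$.
\item[(b)] If $e,e'\in E_1$ intersect and have level at least $\ell$, and $0<b\le\min\{b_e,b_{e'}\}$, then
\[
b^2(x_{z(e)}-x_{z(e')})^2\lesssim16^{-\ell}Q_1(x)/d .
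\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\ell\ge0$ and consider only hyperedges of level at least $\ell$. We run multiplicative weights for $T=\lceil14\ln n\rceil$ rounds, with threshold $\tau=C32^{-\ell}/d$. Each pair $(e,v)$ with $v\in e$ has a score, initially $1$. In round $t$, let $\pi_t(e,\cdot)$ be the scores normalized to sum to $1$ on $e$, and put
\[
Q^t(x)=\sum_{e}\sum_{v\in e}\pi_t(e,v)\,y_{e,v}(x)^2\le f(x).
\]
Let $\Pi x$ minimize $Q^t$ among the vectors that agree with $x$ on $U_\ell$. Modulo the kernel of $Q^t$, the map $\Pi$ is a $Q^t$-orthogonal projection of rank at most $|U_\ell|$. Define
\[
\mathcal R(e,v)=\max\{y_{e,v}(\Pi x)^2:Q^t(x)\le1\}.
\]
If $x^1,x^2,\dots$ is a $Q^t$-orthonormal basis of the range of $\Pi$, then $\mathcal R(e,v)=\sum_iy_{e,v}(x^i)^2$. Hence
\begin{equation}\label{eq:trace}
\sum_{e,v}\pi_t(e,v)\mathcal R(e,v)=\sum_iQ^t(x^i)\le|U_\ell| .
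\end{equation}

We also have $\mathcal R(e,v)=\E\,y_{e,v}(\Pi X)^2$, where $X$ is the centered Gaussian vector whose covariance is the pseudoinverse of the Laplacian of $Q^t$. A sample of $\Pi X$ takes two diagonally dominant solves. As in \cite{SS11}, $O(\log m)$ samples estimate all the $\mathcal R(e,v)$ within a factor $2$. \emph{Mark} the pairs whose estimate is at least $\tau$, and double their scores. Marked pairs have $\mathcal R\ge\tau/2$, and unmarked pairs have $\mathcal R\le2\tau$.

Let $\pi_t(e)$ be the total $\pi_t$-mass of the marked pairs of $e$. By \eqref{eq:trace}, $\sum_e\pi_t(e)\le2|U_\ell|/\tau$. Discard $e$ if one of its pairs is marked in at least $T/4$ rounds. The final total score of such an $e$ is at least $2^{T/4}$ and at most $n\exp(\sum_t\pi_t(e))$. So $\sum_t\pi_t(e)\ge T/10$. It follows that at most $20|U_\ell|/\tau\le2^{-\ell}m/20$ hyperedges are discarded, when the constant in $\tau$ is large.

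Do this for every $\ell$. Let $E_1$ consist of the hyperedges never discarded, let $\bar Q_\ell$ be the average of the forms $Q^t$ for level $\ell$, and put $Q_1=\sum_\ell2^{-\ell}\bar Q_\ell$.

For $\ell=0$ the map $\Pi$ is the identity. Averaging over the rounds in which $(e,v)$ is unmarked gives (a). For (b), take $v\in e\cap e'$. Both $(e,v)$ and $(e',v)$ are unmarked in at least half of the rounds for level $\ell$. Both centers lie in $U_\ell$, so in such a round
\[
b\,|x_{z(e)}-x_{z(e')}|\le|y_{e,v}(\Pi x)|+|y_{e',v}(\Pi x)|\le\sqrt{8\tau Q^t(x)} .
\]
Averaging the squares gives $b^2(x_{z(e)}-x_{z(e')})^2\le16\tau\bar Q_\ell(x)\le16\tau2^\ell Q_1(x)$, which is (b).
\end{proof}

\subsection{Lists and Measurements}

We next choose the hyperedges over which each vertex will be averaged. A vertex $v$ has lists $\cL_1(v),\cL_2(v),\dots$, which are filled in this order. The list $\cL_\ell(v)$ is \emph{full} when it holds $d64^\ell$ hyperedges. Put $M_\ell=C128^\ell$ for a large integer $C$.

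Process the hyperedges of $E_1$ in order of nonincreasing weight. When $e$ is processed, let $\ell(v)$ be the current number of full lists of $v$, and do the following.
\begin{enumerate}
\item Give each pair $(e,v)$ with $v\in e$ the level $\min\{\ell(v),\lev(e)\}$.
\item If for every $\ell$ at most $M_\ell$ of these pairs have level $\ell$, \emph{accept} them all and put $e$ into $E'$. Otherwise choose an $\ell$ for which this fails, accept exactly $M_\ell$ pairs of level $\ell$, and leave $e$ out of $E'$.
\item For each accepted pair with $\ell(v)<\lev(e)$, append $e$ to $\cL_{\ell(v)+1}(v)$.
\end{enumerate}
For an accepted pair $(e,v)$ of level $\ell$, either $\lev(e)=\ell$ or $e$ is appended to $\cL_{\ell+1}(v)$. With \eqref{eq:unhit}, this shows that
\begin{equation}\label{eq:degrees}
\text{a vertex is in at most }2d64^{\ell+1}\text{ accepted pairs of level }\ell,\text{ and a hyperedge in at most }M_\ell .
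\end{equation}
Hence $|E_1\setminus E'|\le\sum_\ell2dn64^{\ell+1}/M_\ell\le m/10$, and $|E'|\ge0.8m$. Note also that each $e\in\cL_\ell(v)$ has $\lev(e)\ge\ell$, and that $(e,v)$ is then an accepted pair of level $\ell-1$.

Let $Q_2$ be the sum of $2^{-\ell}M_\ell^{-1}y_{e,v}^2$ over all accepted pairs, where $\ell$ is the level of the pair. Then $Q_2\le2f$. Compute a Laplacian form $Q$ with $\Ot(n)$ edges that approximates $Q_1+Q_2$ within a factor $2$. We work in the space of pairs $(x,g)\in(\R^V/\ker Q)\times\R^E$, with
\[
\|(x,g)\|^2=\big(Q(x)+\|g\|_2^2\big)/d .
\]
We will only encode pairs with $g=(g_e(x))_e$. For these, $\|(x,g)\|^2\lesssim\Phi:=f(x)/d$.

Put $X^0_v=x_v$. When $\cL_\ell(v)$ is full, put
\[
X_v^\ell=\avg_{e\in\cL_\ell(v)}x_{z(e)} .
\]
For $\ell\ge1$, let $\cT_\ell$ consist of the pairs $(v,b)$ such that $\cL_\ell(v)$ is full, $b$ is one of the values $b_e$ occurring in $E$, and $b\le b_e$ for all $e\in\cL_\ell(v)$. Then $\cT_{\ell+1}\subseteq\cT_\ell$ and $|\cT_\ell|=\Ot(n)$. For $\ell\ge0$, let $\cI_\ell$ consist of the pairs $(e,v)$ of level $\ell$ with $e\in E'$. If $(e,v)\in\cI_\ell$ and $\ell\ge1$, then $(v,b_e)\in\cT_\ell$, because the list was full before $e$ was processed.

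Write $\sigma^\ell_{v,b}=b(x_v-X_v^\ell)$, so that $\sigma^0=0$. We use three families of linear measurements of $(x,g)$:
\begin{align*}
\iota^\ell_{v,b}&=\sigma^\ell_{v,b}-\sigma^{\ell-1}_{v,b}=b(X_v^{\ell-1}-X_v^\ell), &&(v,b)\in\cT_\ell,\\
\mu^\ell_{v,b}&=\avg_{e\in\cL_\ell(v)}\frac{b}{\sqrt{w_e}}\,g_e, &&(v,b)\in\cT_\ell,\\
\nu^\ell_{e,v}&=y_{e,v}-\sigma^\ell_{v,b_e}=b_e(X_v^\ell-x_{z(e)}), &&(e,v)\in\cI_\ell .
\end{align*}
When $g=(g_e(x))_e$, the triangle inequality gives
\begin{equation}\label{eq:mask}
|\sigma^\ell_{v,b}|\le\mu^\ell_{v,b} .
\end{equation}

\begin{lemma}\label{lem:rows}
Each of $\iota^\ell$, $\mu^\ell$ and $\nu^\ell$ satisfies the hypotheses of Theorem~\ref{thm:linear} with $\rho=O(4^{-\ell})$ and $D=(2^\ell d)^{O(1)}$.
\end{lemma}

\begin{proof}
We first bound single rows. Lemma~\ref{lem:centers}(a) gives norm $O(1)$ for $\nu^0_{e,v}=y_{e,v}$, and for $\iota^1_{v,b}$, which is an average of the functionals $(b/b_e)y_{e,v}$. Every other row of $\iota^\ell$ or $\nu^\ell$ is an average of functionals $b(x_{z(e)}-x_{z(e')})$. In each of them $e,e'\in E_1$ both contain $v$ and have level at least $\ell-1$, and $b\le\min\{b_e,b_{e'}\}$. So Lemma~\ref{lem:centers}(b) gives norm $O(4^{-\ell})$. By Cauchy--Schwarz, $(\mu^\ell_{v,b})^2\le\|g\|_2^2/(d64^\ell)$, so these rows have norm at most $8^{-\ell}$.

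Next we bound sums of squares. The sum of $y_{e,v}^2$ over accepted pairs of level $\ell$ is at most $2^\ell M_\ell Q_2$. Since $b$ ranges over powers of two below the values $b_e$ in the list,
\[
\sum_b(\sigma^\ell_{v,b})^2\le2\sum_{e\in\cL_\ell(v)}y_{e,v}^2,\qquad\sum_b(\mu^\ell_{v,b})^2\le2\sum_{e\in\cL_\ell(v)}g_e^2 .
\]
Summing the first inequality over $v$ handles $\iota^\ell=\sigma^\ell-\sigma^{\ell-1}$. It also handles $\nu^\ell=y-\sigma^\ell$, since by \eqref{eq:degrees} each $(v,b)$ is used by at most $2d64^{\ell+1}$ pairs. The second inequality handles $\mu^\ell$, since a hyperedge lies in at most $M_{\ell-1}$ of the lists $\cL_\ell(v)$.
\end{proof}

\subsection{Constructing the Energy Code}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Apply Theorem~\ref{thm:linear} with $\theta=2^{-\ell}$ to each of the three families at each level, on disjoint sets of sites. Fix $x$. At scale $h$ we obtain vectors $\hat\iota^\ell,\hat\mu^\ell,\hat\nu^\ell$ that approximate $\iota^\ell/h,\mu^\ell/h,\nu^\ell/h$ within $2^{-\ell}$ at every site. By Lemma~\ref{lem:rows}, their representations satisfy
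\begin{equation}\label{eq:counts}
\tot{N}\lesssim4^{-\ell}\Phi,\qquad\tot{Z}\le(2^\ell d)^{O(1)}\Phi,
\end{equation}
and $\tot{c}\lesssim4^{-\ell}(\ell+\log d)\Phi$. We combine them by two sequences of gates.

\emph{Upward gates.} Let $\hat\sigma^0=0$. For $\ell=1,2,\dots$ compute on $\cT_\ell$
\[
\hat\sigma^\ell=(\hat\sigma^{\ell-1}+\hat\iota^\ell)\cdot\one[\hat\mu^\ell\ne0].
\]
Where $\hat\mu^\ell=0$, inequality \eqref{eq:mask} gives $|\sigma^\ell|/h\le2^{-\ell}$. Elsewhere the error grows by at most $2^{-\ell}$. By induction, $\|\hat\sigma^\ell-\sigma^\ell/h\|_\infty\le1-2^{-\ell}$.

The output of this gate vanishes wherever $\hat\mu^\ell$ does. By Lemma~\ref{lem:gate}(i) and (ii), its values of $N$ and $Z$ are at most those of $\hat\mu^\ell$. So $\hat\sigma^\ell$ satisfies \eqref{eq:counts}. This is the point of the factor $\one[\hat\mu^\ell\ne0]$: the rows $\sigma^\ell$ need not be short, but their nonzero values now lie in few pieces.

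\emph{Downward gates.} For $(e,v)\in\cI_\ell$, the number $\hat y_{e,v}=\hat\sigma^\ell_{v,b_e}+\hat\nu^\ell_{e,v}$ is within $1$ of $y_{e,v}/h$. Start with $\hi=\lo=0$ above the top level. For decreasing $\ell$, use one gate to compute, for all $e\in E'$,
\begin{align*}
\hi^\ell_e&=\max\Big\{\hi^{\ell+1}_e,\ \max_{v:(e,v)\in\cI_\ell}(\hat y_{e,v}-2)_+\Big\},\\
\lo^\ell_e&=\max\Big\{\lo^{\ell+1}_e,\ \max_{v:(e,v)\in\cI_\ell}(-\hat y_{e,v}-2)_+\Big\},
\end{align*}
where an empty maximum is $0$. By \eqref{eq:degrees}, this gate has degrees $(2^\ell d)^{O(1)}$.

Both outputs vanish when $g_e(x)\le h$. So \eqref{eq:level} gives $\tot{Z}\lesssim f(x)=d\Phi$ for them. By Lemma~\ref{lem:gate}(ii), the number of pieces meeting them is at most the sum over $i\ge\ell$ of the numbers meeting $\hat\sigma^i$ and $\hat\nu^i$. So the outputs satisfy \eqref{eq:counts} as well.

\emph{The output.} A last gate, with parameter $d$, computes
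\[
u_h(e)=\frac{\sqrt{w_e}}{b_e}\,(\hi^0_e+\lo^0_e),
\]
and we restrict the code to these sites. Every pair $(e,v)$ with $v\in e\in E'$ belongs to some $\cI_\ell$. Since $z(e)\in e$,
\[
g_e(x)=\frac{\sqrt{w_e}}{b_e}\Big(\max_{v\in e}(y_{e,v})_++\max_{v\in e}(-y_{e,v})_+\Big).
\]
Each of $\hi_e^0$ and $\lo^0_e$ lies below the corresponding maximum divided by $h$, by at most $3$. Thus $g_e(x)/h-12\le u_h(e)\le g_e(x)/h$, and $u_h(e)=0$ when $g_e(x)\le h$. The pieces have disjoint supports, and $\tot{N}\lesssim\Phi$.

\emph{Cost.} The inputs of both gates at level $\ell$ satisfy \eqref{eq:counts}, up to a change of constants. Give these gates the parameter $R=(2^\ell d)^{C'}$ for a large integer $C'$. By Lemma~\ref{lem:gate}(i), each adds $O(4^{-\ell}(\ell+\log d)\Phi)$ to $\tot{c}$. The last gate adds $O(\Phi\log d)$. Summing over $\ell$ gives $\tot{c}\lesssim\Phi\log d$, so the rate is $\log d$.

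\emph{Running time.} The centers, the lists, the form $Q$ and the input relations of the gates take time $\Ot(\sum_e|e|+n)$. Theorem~\ref{thm:linear} requires preprocessing only for the families with $D\le2^\kappa$. Such a family has $\Ot(n2^{O(\kappa)})$ rows, each with $2^{O(\kappa)}$ nonzero coefficients. A multiplication by its Gram matrix consists of two sparse multiplications and one solve in the Laplacian of $Q$, which has $\Ot(n)$ edges. All preprocessing therefore takes time $\Ot(n^{1+\delta})$. We used $O(\log n)$ gates, so the code is fast by Lemma~\ref{lem:gate}.
\end{proof}

{\small
\begin{thebibliography}{KKTY21b}

\bibitem[ACK+16]{ACK16} A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D. Woodruff, and Q. Zhang. On sketching quadratic forms. \emph{ITCS}, 2016.

\bibitem[BKMT26]{BKMT26} A. Basu, P. K. Kothari, R. Meka, and S. Tudose. Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.

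\bibitem[BL06]{BL06} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 2006.

\bibitem[BSS14]{BSS14} J. Batson, D. Spielman, and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM Review}, 2014.

\bibitem[BST19]{BST19} N. Bansal, O. Svensson, and L. Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. \emph{FOCS}, 2019.

\bibitem[CCF04]{CCF04} M. Charikar, K. Chen, and M. Farach-Colton. Finding frequent items in data streams. \emph{Theoret. Comput. Sci.}, 2004.

\bibitem[CKN20]{CKN20} Y. Chen, S. Khanna, and A. Nagda. Near-linear size hypergraph cut sparsifiers. \emph{FOCS}, 2020.

\bibitem[CLM+15]{CLM15} M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, and A. Sidford. Uniform sampling for matrix approximation. \emph{ITCS}, 2015.

\bibitem[FM99]{FM99} A. Frieze and M. Molloy. Splitting an expander graph. \emph{J. Algorithms}, 1999.

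\bibitem[HSS11]{HSS11} B. Haeupler, B. Saha, and A. Srinivasan. New constructive aspects of the Lov\'asz Local Lemma. \emph{J. ACM}, 2011.

\bibitem[JLS23]{JLS23} A. Jambulapati, Y. P. Liu, and A. Sidford. Chaining, group leverage score overestimates, and fast spectral hypergraph sparsification. \emph{STOC}, 2023. arXiv:2209.10539.

\bibitem[JRT24]{JRT24} A. Jambulapati, V. Reis, and K. Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. \emph{SODA}, 2024.

\bibitem[KKTY21a]{KKTY21} M. Kapralov, R. Krauthgamer, J. Tardos, and Y. Yoshida. Spectral hypergraph sparsifiers of nearly linear size. \emph{FOCS}, 2021.

\bibitem[KKTY21b]{KKTY21b} M. Kapralov, R. Krauthgamer, J. Tardos, and Y. Yoshida. Towards tight bounds for spectral sparsification of hypergraphs. \emph{STOC}, 2021.

\bibitem[Lee23]{Lee23} J. R. Lee. Spectral hypergraph sparsification via chaining. \emph{STOC}, 2023.

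\bibitem[LNNT16]{LNNT16} K. G. Larsen, J. Nelson, H. L. Nguyen, and M. Thorup. Heavy hitters via cluster-preserving clustering. \emph{FOCS}, 2016.

\bibitem[LS15]{LS15} Y. T. Lee and H. Sun. Constructing linear-sized spectral sparsification in almost-linear time. \emph{FOCS}, 2015.

\bibitem[LS17]{LS17} Y. T. Lee and H. Sun. An SDP-based algorithm for linear-sized spectral sparsification. \emph{STOC}, 2017.

\bibitem[LZ26]{LZ26} C. Liu and Y. Zhang. Rank-independent spectral hypergraph sparsification via global-dictionary chaining. arXiv:2607.09074, 2026.

\bibitem[MT10]{MT10} R. Moser and G. Tardos. A constructive proof of the general Lov\'asz Local Lemma. \emph{J. ACM}, 2010.

\bibitem[NI92]{NI92} H. Nagamochi and T. Ibaraki. Computing edge-connectivity in multigraphs and capacitated graphs. \emph{SIAM J. Discrete Math.}, 1992.

\bibitem[Nov62]{Nov62} A. Novikoff. On convergence proofs on perceptrons. \emph{Symposium on the Mathematical Theory of Automata}, 1962.

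\bibitem[Pis81]{Pis81} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--81.

\bibitem[RR26]{RR26} V. Reis and T. Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.

\bibitem[SS11]{SS11} D. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 2011.

\bibitem[ST14]{ST14} D. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 2014.

\bibitem[SY19]{SY19} T. Soma and Y. Yoshida. Spectral sparsification of hypergraphs. \emph{SODA}, 2019.

\end{thebibliography}}

\end{document}
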